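\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{hyp*}{Subset Sum Hypothesis}
\theoremstyle{remark}
\newtheorem*{dfn*}{Definition}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\B{\mathcal{B}}
\def\one{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\herdisc}{\mathsf{herdisc}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dpm}{\{1,-1\}}
\begin{document}

\title{Constructive Discrepancy Minimization Loses a Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bansal (FOCS 2010) showed how to find efficiently, for any $n\times n$ matrix, a coloring whose discrepancy is within a factor $O(\log n)$ of the hereditary discrepancy. An algorithm losing only a constant factor would make every hereditary discrepancy bound constructive at once. We show that Bansal's factor is essentially the best possible. Assume that random subset sum on $m$ numbers of $10m\log m$ bits is $2^{m^{1-o(1)}}$-hard. Then no polynomial time algorithm, and no quasi-polynomial time one, achieves the factor $(\log n)^{1-\varepsilon}$ for any $\varepsilon>0$. The same matrices show that Larsen's factor $O(\sqrt{\log n})$ for root-mean-square discrepancy is optimal in the same sense. The proof has two parts. We show that a slight improvement over random rounding, for a certain projection matrix, gives a fast algorithm for subset sum. We then arrange copies of this matrix in a tree, so that the errors of an efficient algorithm add up from level to level while the hereditary discrepancy stays small.
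\end{abstract}

\section{Introduction}
A \emph{coloring} of the columns of a matrix $M\in\R^{n\times n}$ is a vector $x\in\dpm^n$, and its discrepancy is $\|Mx\|_\infty$. Most upper bounds in discrepancy theory survive the deletion of columns. They are therefore bounds on the \emph{hereditary discrepancy}
\[
\herdisc(M)=\max_{Y\subseteq[n]}\ \min_{x\in\dpm^Y}\|M_Yx\|_\infty ,
\]
where $M_Y$ consists of the columns in $Y$. This quantity also bounds the error needed to round a fractional solution of a linear system~\cite{LSV86}.

The classical proofs of such bounds did not say how to find the coloring. They have since been made constructive one at a time. Spencer's theorem~\cite{Spe85} was made algorithmic by Bansal~\cite{Ban10} and by Lovett and Meka~\cite{LM12}. This year Guo, Fang and Lu proved the Koml\'os and Beck--Fiala conjectures~\cite{GFL26a} (see also~\cite{KL26}) and then gave an algorithm~\cite{GFL26b}. The monograph~\cite{BN26} covers the developments in between. There is also one general guarantee, which needs no information about why the discrepancy is small.

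\begin{thm}[Bansal~\cite{Ban10}]\label{thm:bansal}
Given $M\in\Q^{n\times n}$, a coloring $x$ with $\|Mx\|_\infty=O(\log n)\cdot\herdisc(M)$ can be found in randomized polynomial time.
\end{thm}

The same factor can be obtained in every norm by iterating partial colorings~\cite{DNTT18}. Each round fixes a constant fraction of the remaining columns, and the errors of the $O(\log n)$ rounds are added. The bound of Lovett and Meka for the Beck--Fiala problem pays this logarithm too, and there it has turned out to be avoidable. It is natural to ask whether it is always avoidable, that is, whether a single algorithm makes all hereditary bounds constructive. The best published lower bound we know of rules out only factors below $2$~\cite{AGH17}.

In this work we show that the logarithm is necessary, under a hardness assumption for a classical problem. An instance of \emph{random subset sum} consists of independent uniform numbers $a_1,\dots,a_m$ modulo $m^{10m}$, where $m$ is a power of two, and of $T=\sum_i a_is_i \bmod m^{10m}$ for a uniform $s\in\{0,1\}^m$. The task is to find a subset of the $a_i$ with sum $T$. Call the problem \emph{$S$-hard} if every randomized algorithm running in time $S(m)$ succeeds with probability less than $1/S(m)$ for all large $m$.

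\begin{hyp*}
Random subset sum is $2^{m^{1-\delta}}$-hard for every $\delta>0$.
\end{hyp*}

Random subset sum is a long-standing cryptographic assumption~\cite{IN96}, and numbers of $\Theta(m\log m)$ bits are the range used for public-key encryption in~\cite{LPS10}. The fastest algorithm we know in this range takes time $2^{O(m/\log\log m)}$~\cite{KF15}.

\begin{thm}\label{thm:max}
Assume the Subset Sum Hypothesis and let $\varepsilon>0$. No randomized quasi-polynomial time algorithm, given $M\in\Q^{n\times n}$, finds with probability at least $1/2$ a coloring $x$ with
\[
\|Mx\|_\infty\le(\log n)^{1-\varepsilon}\cdot\herdisc(M).
\]
If random subset sum is $2^{m/\log m}$-hard, the same holds for the factor $\log n/(\log\log n)^{13}$.
\end{thm}

Thus the exponent of $\log n$ in Theorem~\ref{thm:bansal} is optimal. Taking all coordinates of the fractional solution to be $1/2$ shows that the rounding theorem of~\cite{LSV86} cannot be made efficient at a smaller loss either.

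Our reduction also settles the exponent for root-mean-square discrepancy $\|Mx\|_2/\sqrt n$. Larsen~\cite{Lar19} finds a coloring within $O(\sqrt{\log n})$ of the hereditary version of this quantity, which is at most $\herdisc(M)$.

\begin{thm}\label{thm:rms}
Assume the Subset Sum Hypothesis and let $\varepsilon>0$. No randomized quasi-polynomial time algorithm, given $M\in\Q^{n\times n}$, finds with probability at least $1/2$ a coloring $x$ with
\[
\|Mx\|_2/\sqrt n\le(\log n)^{1/2-\varepsilon}\cdot\herdisc(M).
\]
If random subset sum is $2^{m/\log m}$-hard, the same holds for the factor $\sqrt{\log n}/(\log\log n)^{13}$.
\end{thm}

Both theorems hold even if the algorithm is given a number $h\ge\herdisc(M)$ and only has to compete with $h$. So the difficulty lies in finding the coloring, and not in estimating the hereditary discrepancy.

We remark that the entries of our matrices are rationals with $\poly(\log n)$ bits. We do not know whether the theorems hold for $0/1$ matrices, or whether they follow from a worst-case assumption.

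\section{Outline of Reduction}\label{sec:outline}
We first fix the parameters. Throughout, $\alpha\ge20$ is a fixed even integer, $L$ is a power of two that is sufficiently large in terms of $\alpha$, and $K$ is a power of two with $2\le K\le\sqrt L$. We set
\[
m=L^\alpha,\qquad r=m/K,\qquad Q=m^{10K},\qquad \tau=3\sqrt{(\ln m)/m}.
\]
The reader should think of $K$ as a tiny power of $L$. The reduction passes through the following object.

\begin{dfn*}
A matrix $G\in\Q^{m\times m}$ is a \emph{gadget} if it has these two properties.
\begin{enumerate}
\item[(G1)] Every row has Euclidean norm at most $1$, and every entry has absolute value at most $\tau$.
\item[(G2)] For every $w\in\{0,1\}^m$ and every $J\subseteq[m]$ with $|J|\le r/2$, there is $v\in\Z^m$ with
\[
v\equiv w \pmod 2,\qquad v_J=w_J,\qquad \|v\|_\infty\le5m^2Q,\qquad \|Gv\|_\infty\le1/L .
\]
\end{enumerate}
\end{dfn*}

By (G1), random signs give a vector $v$ of any prescribed parity with $\|Gv\|_\infty=O(\sqrt{\log m})$. Property (G2) says that far better vectors exist, even when a few coordinates are frozen. In Section~\ref{sec:subsetsum} we turn a subset sum instance into a gadget for which reaching error $1/K$ is enough to solve the instance, with running time and inverse success probability $2^{O((m/K)\log m)}$.

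This alone says nothing about hereditary discrepancy, since the good vectors have huge coordinates and are not colorings. The link is provided by our main technical result.

\begin{thm}[Main Amplification Lemma]\label{thm:amplify}
Given $G\in\Q^{m\times m}$ and $p\in\{0,1\}^m$, one can construct a matrix $M\in\Q^{n\times n}$, with $L\le\log n\le15LK\log m$, such that
\begin{enumerate}
\item[(i)] If $G$ is a gadget, then $\herdisc(M)\le40K\log^2m$.
\item[(ii)] From any $x\in\dpm^n$ one can compute $v\in\Z^m$ with $v\equiv p\pmod2$ and
\[
\frac{\|Gv\|_2}{\sqrt m}\le\min\left\{\frac{\|Mx\|_\infty}{L},\ \frac{\|Mx\|_2}{\sqrt{nL}}\right\}.
\]
\end{enumerate}
Both computations take time polynomial in $n$ and the bit length of $G$.
\end{thm}

Since $\log n$ is not much larger than $L$, a coloring within $(\log n)^{1-\varepsilon}$ of $\herdisc(M)$ yields a vector $v$ with error below $1/K$. This gives Theorem~\ref{thm:max}, and the second bound in (ii) gives Theorem~\ref{thm:rms}.

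\subsection{Adding Errors Along a Tree}
The columns of $M$ are the leaves of a tree. At each node $u$ the children are sorted into bins, and the total color under each bin gives an integer vector $v_u$. A row of $M$ follows a path down the tree. At each node it picks up one coordinate of $Gv_u$, with either sign. If an algorithm leaves error $\eta$ at every node, then some row collects $L\eta$. This is part (ii).

Part (i) must hold after an arbitrary deletion of leaves. If few bins at a node remain occupied, the error there is tiny because the entries of $G$ are tiny. If nearly all children survive, then nearly all bins can supply huge totals, and (G2) makes the error tiny. In between these two cases the error may be of order one, and it must be kept from accumulating.

For this we add a correction term to each row. A child with many occupied bins controls its own correction, and can use it to cancel the error inherited from its ancestors. The corrections at a node average to zero, so this pushes the inherited error onto the other children. Those have few occupied bins, and they can pass it on almost without increase. Averaging to zero is also what makes the corrections useless to an algorithm in part (ii).

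\section{Comparison with Earlier Lower Bounds}
Charikar, Newman and Nikolov~\cite{CNN11} showed that it is NP-hard to tell discrepancy $0$ from discrepancy $\Omega(\sqrt n)$. Their instances have large hereditary discrepancy in both cases, as they must by Theorem~\ref{thm:bansal}. Austrin, Guruswami and H{\aa}stad~\cite{AGH17} obtained the factor $2$ for hereditary discrepancy. Approximating the \emph{value} of $\herdisc(M)$, which is possible within $O(\log^{3/2}n)$~\cite{MNT20}, is a different problem from the one we study.

The idea of collecting errors along the paths of a tree comes from Hoffman's example (see~\cite{Mat13}). It also appears in the three permutations counterexample~\cite{NNN12} and in Kunisky's matrices~\cite{Kun23}. In those examples every coloring accumulates error. In ours the accumulation can be avoided on every set of columns, but not efficiently.

A separate line of work gives evidence that very good colorings of random matrices, or of numbers, are hard to find~\cite{GKPX22,VV25,HRRY17}. Those colorings have discrepancy far below the hereditary discrepancy. Section~\ref{sec:subsetsum} proves a statement of this kind, and what matters for us is that hardness sets in only a factor of about $K$ below random rounding. That section borrows three ideas. Splitting subset sum into digits and carries is from~\cite{LPS10}. Recovering the subset from predictions of its parities is from~\cite{IN96}. Testing with the cosine of an inner product with a short dual vector is standard for lattices; see~\cite{AR05}.

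\section{Preliminaries}
\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and $\one$ for the all-ones vector. The function $\log$ is to base $2$. The restriction of a vector $v$ to a set $J$ of coordinates is $v_J$. The support function of a convex body $\B$ is $h_\B(y)=\max_{b\in\B}\ip{b,y}$.

\subsection{Partial coloring}
We use the partial coloring lemma of Lovett and Meka. The form below follows from theirs by letting the approximation parameter tend to zero.

\begin{thm}[\cite{LM12}]\label{thm:lm}
Let $g_1,\dots,g_q\in\R^\nu$ and $x\in[-1,1]^\nu$, and let $c_1,\dots,c_q\ge0$ satisfy $\sum_j\exp(-c_j^2/16)\le\nu/16$. Then some $x'\in[-1,1]^\nu$ has at least $\nu/2$ coordinates in $\dpm$ and satisfies $|\ip{x'-x,g_j}|\le c_j\|g_j\|_2$ for all $j$.
\end{thm}

The lemma allows thresholds equal to zero, which lets us preserve two sums almost exactly.

\begin{claim}\label{claim:round}
Let $\nu\le2m$, let $g_1,\dots,g_m\in\R^\nu$ have Euclidean norm at most $\sigma$, and let $g,g',x\in[-1,1]^\nu$. There is $x'\in\dpm^\nu$ with $|\ip{x'-x,g_k}|=O(\sigma\log^{3/2}m)$ for all $k$, and with $|\ip{x'-x,g}|,|\ip{x'-x,g'}|\le128$.
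\end{claim}
\begin{proof}
While at least $64$ coordinates lie in $(-1,1)$, apply Theorem~\ref{thm:lm} to those coordinates. Use threshold $4\sqrt{\ln m}$ for each $g_k$ and threshold $0$ for $g$ and $g'$. The sum of exponentials is $3\le64/16$. There are at most $\log(2m)$ rounds. Then round the remaining coordinates arbitrarily. This last step changes the products with $g,g'$ by at most $128$, and those with the $g_k$ by at most $16\sigma$.
\end{proof}

\subsection{Flatness and list decoding}
The next statement follows by applying Banaszczyk's transference bound $\mu(\mathcal L)\lambda_1(\mathcal L^*)\le\nu/2$~\cite{Ban93} in the Euclidean norm given by the John ellipsoid of $\B$.

\begin{thm}[Flatness]\label{thm:flat}
Let $\B\subseteq\R^\nu$ be an origin-symmetric convex body. If $h_\B(y)\ge\nu^2$ for every nonzero $y\in\Z^\nu$, then $\B+\Z^\nu=\R^\nu$.
\end{thm}

\begin{thm}[Goldreich and Levin~\cite{GL89}]\label{thm:gl}
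Given $\eta>0$ and oracle access to $\Phi:\{0,1\}^m\to\dpm$, one can compute in randomized time $\poly(m/\eta)$ a list which, with probability at least $1/2$, contains every $s\in\{0,1\}^m$ with $\E_p[\Phi(p)(-1)^{\ip{p,s}}]\ge\eta$.
\end{thm}

\section{Main Amplification Lemma}
We now prove Theorem~\ref{thm:amplify}. Let $t=m^4Q$ and
\[
\Sigma=[m]\times[2m]\times[t]\times\dpm .
\]
A letter $c=(k,j,\ell,\rho)\in\Sigma$ has \emph{test} $k$, \emph{bin} $j$ and \emph{sign} $\rho$. Two letters that differ only in their sign form a \emph{pair}. The nodes of the tree are the words over $\Sigma$ of length at most $L+1$, and the children of $u$ are the words $uc$. The number of leaves is $n=|\Sigma|^{L+1}$. Since $\log|\Sigma|\le14K\log m$, we have $L\le\log n\le15LK\log m$.

\paragraph{The matrix.} Let $x$ assign a real number to each leaf. We define the following linear functions of $x$.
\begin{itemize}
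\item For every node $u$, let $z_u$ be the sum of $x$ over the leaves under $u$.
\item For $|u|\le L$ and $j\in[2m]$, let $Z_u(j)$ be the sum of $z_{uc}$ over the letters $c$ in bin $j$. Put
\[
v_u=(Z_u(1),\dots,Z_u(m)),\qquad f_u=\frac1{L^2}\sum_{j=1}^{2m}\frac{j}{2m}\,Z_u(j).
\]
\item For $|u|<L$, let $F_u(k,j,\ell)=f_{u(k,j,\ell,1)}+f_{u(k,j,\ell,-1)}$, and let $\bar F_u(k)$ be its average over $j$ and $\ell$.
\item Let $e_u=0$ at the root. For $|u|<L$ and $c=(k,j,\ell,\rho)$, let
\begin{equation}\label{eq:step}
e_{uc}=e_u+\rho\,(Gv_u)_k+F_u(k,j,\ell)-\bar F_u(k).
\end{equation}
\end{itemize}
Let $M_0$ be the $n\times n$ matrix whose row indexed by the leaf $uc$ is the linear form $e_u$. Thus each form $e_u$ with $|u|=L$ is repeated $|\Sigma|$ times.

To encode $p$, give each node a bit $\pi(u)$, starting with $0$ at the root. Suppose $\pi(u)$ is known and $|u|\le L$. For each $j\le m$, give one child in bin $j$ the bit $p_j$. Give one child in bin $m+1$ the bit $\pi(u)+\sum_jp_j \bmod 2$, and give all other children the bit $0$. Let $Y_p$ be the set of leaves with bit $1$. By induction from the leaves, the number of elements of $Y_p$ under any node $u$ has parity $\pi(u)$.

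The matrix $M$ is $M_0$ with the columns outside $Y_p$ replaced by zero. Clearly $\herdisc(M)\le\herdisc(M_0)$.

We begin with part (ii).

\begin{claim}\label{claim:add}
For any $x$, let $\eta=\min_{|u|<L}\|Gv_u\|_2/\sqrt m$. Then $\|M_0x\|_\infty\ge L\eta$ and $\|M_0x\|_2^2\ge nL\eta^2$.
\end{claim}
\begin{proof}
At a node $u$ with $|u|<L$, choose $k$ and $\rho$ with $\rho(Gv_u)_k\ge\eta$. Then choose $j,\ell$ with $F_u(k,j,\ell)\ge\bar F_u(k)$. The resulting child has $e_{uc}\ge e_u+\eta$. Doing this $L$ times from the root proves the first bound.

For the second bound, follow a uniformly random path. Given $u$, the increment $e_{uc}-e_u$ has mean zero. Since $\rho$ is uniform and independent of $k,j,\ell$, its second moment is at least $\E_k(Gv_u)_k^2\ge\eta^2$. The increments are martingale differences, so their second moments add.
\end{proof}

Given a coloring, replace its entries outside $Y_p$ by zero and call the result $x$. Then $M_0x$ is the image of the coloring under $M$, and $v_u\equiv p\pmod2$ for all $|u|<L$. The vector $v_u$ minimizing $\|Gv_u\|_2$ proves part (ii).

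We prove part (i) in the rest of this section. Let $G$ be a gadget, and fix an arbitrary set $Y$ of leaves. We will color $Y$, and set $x=0$ elsewhere, so that $\|M_0x\|_\infty\le40K\log^2m$.

Let $n_u$ be the number of elements of $Y$ under $u$, and call $u$ \emph{alive} if $n_u>0$. An integer $z$ is \emph{admissible} for $u$ if $z\equiv n_u\pmod2$ and $|z|\le\min\{2,n_u\}$. An admissible value is thus $\pm1$ for a leaf in $Y$, and $0$ for any other leaf.

For a node $u$ with $|u|\le L$, let $b_j$ be the sum of the largest admissible values of its children in bin $j$. Then $b_j$ is at least the number of alive children in the bin. Sums of admissible values of these children give exactly the integers in $[-b_j,b_j]$ with the parity of $b_j$. Call $Z\in\Z^{2m}$ \emph{feasible} for $u$ if every $Z(j)$ is such an integer. A bin is \emph{occupied} if $b_j>0$. We distinguish nodes as follows.
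\begin{itemize}
\item A node $u$ with $|u|\le L$ is \emph{wide} if at least $m/L^3$ of its bins are occupied, and \emph{narrow} otherwise.
\item For $|u|<L$, let $\mu_u(k)$ be the fraction of the $2mt$ pairs with test $k$ that contain a wide child of $u$. The node $u$ is \emph{saturated} if $\mu_u(k)>1-1/(8K)$ for some $k$.
\end{itemize}
A saturated node is wide. A narrow node has $\mu_u(k)\le1/(2L^3)$ for every $k$.

The next claim says what can be done at a single node.

\begin{claim}\label{claim:node}
Let $|u|\le L$ and let $z$ be admissible for $u$. Let $f$ be a real number, with $|f|\le L$ if $u$ is wide and $f=0$ if $u$ is narrow. There is a feasible $Z$ with
\[
\sum_jZ(j)=z,\qquad \Big|\frac1{L^2}\sum_j\frac j{2m}Z(j)-f\Big|\le\frac1L ,
\]
such that $v=(Z(1),\dots,Z(m))$ satisfies $\|Gv\|_\infty\le\log^2m$. If $u$ is narrow or saturated, then moreover $\|Gv\|_\infty\le1/L$.
\end{claim}
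\begin{proof}
\emph{Suppose first that $u$ is not saturated.} We choose a real vector $\tilde Z$ and then round it. If $u$ is narrow, let $\tilde Z=0$. If $u$ is wide, let $q=m/(4L^3)$. Put $\tilde Z(j)=\beta$ on the $q$ occupied bins of largest index, $\tilde Z(j)=-\beta$ on the $q$ occupied bins of smallest index, and $\tilde Z(j)=0$ elsewhere. The sums of the indices in these two groups differ by at least $q^2$. So we can arrange $L^{-2}\sum_j(j/2m)\tilde Z(j)=f$ with
\[
|\beta|\le2mL^3/q^2=32L^9/m .
\]
Then $\sum_j\tilde Z(j)=0$ and $\|\tilde Z\|_2\le32L^9/\sqrt m\le1$. By (G1), the first $m$ coordinates of $\tilde Z$ are mapped by $G$ into $[-1,1]^m$.

In each occupied bin, $\tilde Z(j)$ lies between two feasible values at distance $2$. We choose among them by Claim~\ref{claim:round}. The vectors $g_k$ are the rows of $G$, extended by zeros to $[2m]$ and restricted to the occupied bins. The two special vectors are $\one$ and $(j/2m)_j$. We may take $\sigma=1$, and if $u$ is narrow we may take $\sigma=\tau\sqrt{m/L^3}=3L^{-3/2}\sqrt{\ln m}$. We obtain a feasible vector whose sum is at most $128$ in absolute value.

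This sum and $z$ both have the parity of $n_u$. Also $|z|\le\sum_jb_j$, because $\sum_jb_j$ has that parity and is positive when $u$ is alive. Hence at most $65$ changes of single coordinates by $\pm2$ bring the sum to $z$ while keeping feasibility. They move $Gv$ by at most $130\tau$ in each coordinate.

Altogether the error in $f$ is at most $258/L^2\le1/L$. If $u$ is wide, then $\|Gv\|_\infty=O(\log^{3/2}m)\le\log^2m$. If $u$ is narrow, then $\|Gv\|_\infty=O(L^{-3/2}\log^2m)\le1/L$.

\emph{Now suppose that $u$ is saturated}, and let $k$ be a test witnessing this. Call a bin \emph{heavy} if it has at least $t/2$ alive children. Fewer than $mt/(4K)$ pairs with test $k$ lack a wide child, and every bin that is not heavy contains more than $t/2$ of them. So fewer than $m/(2K)=r/2$ bins are not heavy.

Let $w_j\in\{0,1\}$ be the parity of $b_j$. Apply (G2) to $(w_1,\dots,w_m)$, with $J$ the set of bins in $[m]$ that are not heavy. Let $Z(1),\dots,Z(m)$ be the coordinates of the resulting vector $v$. They are feasible, since $5m^2Q\le t/2$, and $\|Gv\|_\infty\le1/L$.

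At least $3m/4$ of the bins $m+1,\dots,2m$ are heavy, so two heavy ones $j_1<j_2$ satisfy $j_2-j_1\ge m/2$. Put $Z(j)=w_j$ in the other bins above $m$. The equations $\sum_jZ(j)=z$ and $L^{-2}\sum_j(j/2m)Z(j)=f$ now have a unique real solution $(Z(j_1),Z(j_2))$. Its entries are $O(m^3Q)$, which is much smaller than $t/2$. Move $Z(j_2)$ by at most $1$ to an integer of parity $w_{j_2}$, and move $Z(j_1)$ by the opposite amount. The sum is still $z$, so $Z(j_1)$ is an integer of parity $w_{j_1}$. The vector is feasible, and the error in $f$ is at most $1/L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amplify}(i)]
We work from the root down. Every node receives an admissible value $z_u$, and every node with $|u|\le L$ receives a target $\tilde f_u$. The root receives any admissible value and the target $0$. At a node $u$ with $|u|\le L$, we apply Claim~\ref{claim:node} to $z_u$ and $\tilde f_u$. We then split each bin total into admissible values for the children in that bin.

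The values given to the leaves form a coloring $x$ of $Y$. For this coloring the $z_u$ are the true sums, and $|f_u-\tilde f_u|\le1/L$. Define $\tilde e_u$ by the recursion~\eqref{eq:step} with every $f$ replaced by $\tilde f$. Then $|e_u-\tilde e_u|\le4|u|/L\le4$, so it suffices to bound $\tilde e_u$.

It remains to choose the targets of the children of a node $u$ with $|u|<L$. At that point $\tilde e_u$ is known. If $u$ is saturated, all targets are $0$. Otherwise, for each test $k$, we select one wide child from each pair with test $k$ that contains one. The selected children get the target $-\tilde e_u/(1-\mu_u(k))$, and all others get $0$.

Write $\Lambda=\log^2m$. If $u$ is saturated, then
\begin{equation}\label{eq:sat}
|\tilde e_{uc}|\le|\tilde e_u|+1/L\qquad\text{for all }c .
\end{equation}
If $u$ is not saturated and $c$ has test $k$ and sign $\rho$, then~\eqref{eq:step} gives
\begin{equation}\label{eq:reset}
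\tilde e_{uc}=\rho\,(Gv_u)_k+
\begin{cases}
0&\text{if the pair of $c$ contains a wide child,}\\
\tilde e_u/(1-\mu_u(k))&\text{otherwise.}
\end{cases}
\end{equation}
We now bound the three kinds of nodes other than the root.
\begin{itemize}
\item A wide node has $|\tilde e_u|\le\Lambda+|u|/L\le2\Lambda$. Indeed, if its parent is saturated, then the parent is wide and we use~\eqref{eq:sat} and induction. Otherwise the first case of~\eqref{eq:reset} applies.
\item A narrow child of a wide node has $|\tilde e_u|\le8K\cdot2\Lambda+\Lambda\le17K\Lambda$, by~\eqref{eq:sat} or~\eqref{eq:reset}.
\item A narrow child $uc$ of a narrow node has $|\tilde e_{uc}|\le(1+L^{-3})|\tilde e_u|+1/L$, by~\eqref{eq:reset}.
\end{itemize}
A run of narrow nodes has at most $L$ steps, so $|\tilde e_u|\le2(17K\Lambda+1)\le36K\Lambda$ at every node.

The same induction shows that each target is at most $16K\Lambda$ in absolute value under a wide parent, and at most $72K\Lambda$ under a narrow one. Both numbers are below $L$, and narrow nodes always get the target $0$. So every use of Claim~\ref{claim:node} was legitimate. We conclude that $\|M_0x\|_\infty\le36K\Lambda+4\le40K\Lambda$.
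\end{proof}

\section{Subset Sum from Discrepancy Minimization}\label{sec:subsetsum}
We now build the gadget and derive Theorems~\ref{thm:max} and~\ref{thm:rms}. Since $Q^r=m^{10m}$, each number in a subset sum instance has $r$ digits in base $Q$. Write $a_i=\sum_{j=1}^rA_{ji}Q^{j-1}$. Then $A$ is an $r\times m$ matrix of independent uniform elements of $\{0,\dots,Q-1\}$.

Let $P$ be the orthogonal projection onto the kernel of $A$. Let $H$ be an $m\times m$ Hadamard matrix, and let $D$ be a diagonal matrix of independent random signs. Put
\[
G=HDP/\sqrt m .
\]
This is a rational matrix of bit length $\poly(m)$, and $\|Gv\|_2=\|Pv\|_2$ for all $v$.

\begin{lemma}\label{lemma:gadget}
With probability $1-o(1)$ over $A$ and $D$, the matrix $G$ is a gadget.
\end{lemma}
\begin{proof}
The operator norm of $G$ is at most $1$, which bounds its rows. The columns of $P$ have norm at most $1$. So by Hoeffding's inequality a given entry of $G$ exceeds $\tau$ in absolute value with probability at most $2m^{-9/2}$. A union bound gives (G1).

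For (G2), let $R=2m^3$. We first show that with probability $1-o(1)$, for all $J\subseteq[m]$ with $|J|\le r/2$ and all $y\in\R^m$,
\begin{equation}\label{eq:generic}
1\le\|y\|_\infty\le R\ \text{ and }\ y_i\in\Z\text{ for all }i\notin J\qquad\Longrightarrow\qquad\|Ay\|_\infty\ge1 .
\end{equation}
Suppose that $y$ violates this. Round its coordinates in $J$ away from zero to multiples of $1/(mQ)$. The resulting $y'$ satisfies $1\le\|y'\|_\infty\le R$ and $\|Ay'\|_\infty<2$.

A fixed $y'$ has a coordinate of absolute value at least $1$. Conditioning on the other columns of $A$ shows that $\Pr[\|Ay'\|_\infty<2]\le(4/Q)^r$. There are at most $2^m(2R+1)^m(mQ)^{r/2}$ choices of $J$ and $y'$. So~\eqref{eq:generic} fails with probability at most
\[
(10m^3)^m(16m/Q)^{r/2}\le(10m^3)^m\,m^m\,m^{-5m}=(10/m)^m .
\]

Assume~\eqref{eq:generic}, and fix $J$ and $w$. Consider the symmetric convex body
\[
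\B=\{A^T\theta+\xi:\ \|\theta\|_1\le2m^2,\ \|\xi\|_1\le1/m\},\qquad h_\B(y)=2m^2\|Ay\|_\infty+\|y\|_\infty/m .
\]
If $y$ is supported on $J$, then~\eqref{eq:generic} and scaling give $h_\B(y)\ge2m^2\|y\|_\infty\ge\ip{y,w}$. Hence $w_J$ lies in the projection of $\B$ onto $\R^J$. Choose $b\in\B$ with $b_J=w_J$.

Next let $I=[m]\setminus J$, and let $\B_0=\B\cap\R^I$ be the section on which the coordinates in $J$ vanish. By duality, $h_{\B_0}(y')=\min\{h_\B(y):y_I=y'\}$. Suppose $y_I$ is a nonzero integer vector. If $\|y\|_\infty\le R$, then $h_\B(y)\ge2m^2$ by~\eqref{eq:generic}. If $\|y\|_\infty>R$, the same bound follows from the second term of $h_\B$. Theorem~\ref{thm:flat}, applied to $\B_0/2$, now gives $\B_0+2\Z^I=\R^I$.

Write $w-b=b'-2x$ with $b'\in\B_0$ and $x\in\Z^I$, and let $v=w+2x=b+b'$. Then $v\equiv w\pmod2$ and $v_J=w_J$. Since $v\in2\B$ and $PA^T=0$, we get $\|v\|_\infty\le5m^2Q$ and $\|Gv\|_\infty\le\|Pv\|_2\le2/m$.
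\end{proof}

We next show that a modest improvement over random rounding solves subset sum.

\begin{lemma}\label{lemma:attack}
Suppose that a randomized procedure takes $A$ and $p\in\{0,1\}^m$ and runs in time $2^{O(m/K)}$. Suppose that for every $p$, with probability at least $1/3$ over $A$ and its own coins, it returns $v\in\Z^m$ with
\begin{equation}\label{eq:good}
v\equiv p\pmod2,\qquad\|Pv\|_2\le\sqrt m/K .
\end{equation}
Then random subset sum can be solved in time $2^{O((m/K)\log m)}$ with probability $2^{-O((m/K)\log m)}$.
\end{lemma}
\begin{proof}
Let $s$ be the hidden vector, and let $T_1,\dots,T_r$ be the digits of $T$. Adding the chosen numbers digit by digit gives
\[
(As)_j+\kappa_{j-1}=T_j+Q\kappa_j\qquad(j=1,\dots,r),
\]
with carries $\kappa_0=0$ and $\kappa_j\in\{0,\dots,m\}$. We try all $(m+1)^{r+1}=2^{O((m/K)\log m)}$ values of the carries and of $\ip{\one,s}$. So we may assume that $As$ and $\ip{\one,s}$ are known.

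We describe a predictor for $(-1)^{\ip{p,s}}$. Run the procedure on $A$ and $p$. If it does not return a vector satisfying~\eqref{eq:good}, output a random sign. Otherwise compute $\theta$ with $v=A^T\theta+Pv$.

Choose $\lambda\in\{0,1/m^2,\dots,m/m^2\}$ such that every coordinate of $\xi=Pv+\lambda\one$ is at distance at least $1/(2m^2)$ from the odd integers. This is possible because each coordinate excludes at most one of the $m+1$ values. The number
\[
\phi=\ip{\theta,As}-\lambda\ip{\one,s}+\tfrac12\ip{\one,\xi}
\]
is known to us, and it equals $\ip{v,s}-\ip{\xi,s-\tfrac12\one}$. Let $\Pi=\prod_i\cos(\pi\xi_i/2)$. Output a random sign with mean $\mathrm{sign}(\Pi)\cos(\pi\phi)$.

Since $v\equiv p\pmod 2$, we have
\[
(-1)^{\ip{p,s}}\cos(\pi\phi)=\cos\big(\pi\ip{\xi,s-\tfrac12\one}\big).
\]
The procedure sees only $A$ and $p$, so $s$ is uniform and independent of $\xi$. The mean of the right side over $s$ is therefore $\Pi$. Thus, conditioned on a run satisfying~\eqref{eq:good}, the correlation of our output with $(-1)^{\ip{p,s}}$ is $|\Pi|$. Conditioned on any other run it is $0$.

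We now bound $|\Pi|$. We have $\|\xi\|_2^2\le4m/K^2$. If $|\xi_i|\le1/2$, then $\cos(\pi\xi_i/2)\ge\exp(-2\xi_i^2)$. There are at most $16m/K^2$ other coordinates, and each has $|\cos(\pi\xi_i/2)|\ge1/(2m^2)$. Hence
\[
|\Pi|\ge\exp(-8m/K^2)\,(2m^2)^{-16m/K^2}=:6\eta,\qquad \eta=2^{-O((m/K^2)\log m)} .
\]
Over random $A$, $s$, $p$ and coins, the predictor has correlation at least $2\eta$. Computing the cosine and sampling the output to $\poly(m)$ bits leaves correlation at least $\eta$.

Fix the coins at random, so that the predictor becomes a function of $p$. With probability at least $\eta/2$ over $A$, $s$ and the coins, its correlation with $(-1)^{\ip{p,s}}$ over uniform $p$ is at least $\eta/2$. Theorem~\ref{thm:gl} then puts $s$ on a list with probability at least $1/2$. We test every listed vector against $T$. The success probability is at least $\eta/4$, and the time is as claimed.
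\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:max} and~\ref{thm:rms}]
Suppose that an algorithm achieves the factor $g(n)$, in time $2^{(\log N)^C}$ on inputs of length $N$. Fix an even $\alpha\ge\max\{20,2C+2\}$.

Given $A$ and $p$, choose $D$ and form $G$. Run the algorithm on the matrix $M$ of Theorem~\ref{thm:amplify}, with the bound $h=40K\log^2m$, and extract $v$ by part (ii) of that theorem. The input length is at most $2^{L^2}$, so all this takes time $2^{O(m/K)}$.

By Lemma~\ref{lemma:gadget} and part (i), $\herdisc(M)\le h$ with probability $1-o(1)$. So with probability at least $1/3$, we get $v\equiv p\pmod2$ with $\|Pv\|_2/\sqrt m$ at most $hg(n)/L$ in the setting of Theorem~\ref{thm:max}, or at most $hg(n)/\sqrt L$ in the setting of Theorem~\ref{thm:rms}. Lemma~\ref{lemma:attack} therefore applies provided that, respectively,
\begin{equation}\label{eq:need}
40K^2\log^2m\cdot g(n)\le L\qquad\text{or}\qquad40K^2\log^2m\cdot g(n)\le\sqrt L .
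\end{equation}
Recall that $L\le\log n\le15LK\log m$ and $\log m=\alpha\log L$.

Let $g(n)$ be $(\log n)^{1-\varepsilon}$ or $(\log n)^{1/2-\varepsilon}$, where we may assume $\varepsilon<1/2$. Take $K$ to be the largest power of two not exceeding $L^{\varepsilon/4}$. In either case the left side of~\eqref{eq:need}, divided by the right side, is $O(K^3L^{-\varepsilon}\log^3m)=o(1)$. Also $(m/K)\log m=o(m^{1-\delta})$ for $\delta=\varepsilon/(5\alpha)$. So for infinitely many $m$, Lemma~\ref{lemma:attack} solves subset sum in time $2^{m^{1-\delta}}$ with probability at least $2^{-m^{1-\delta}}$. This contradicts the Subset Sum Hypothesis.

Finally, let $g(n)$ be $\log n/(\log\log n)^{13}$ or $\sqrt{\log n}/(\log\log n)^{13}$. Take $K$ to be the power of two in $[\log^3m,2\log^3m)$. The ratio of the two sides of~\eqref{eq:need} is $O(K^3\log^3m/\log^{13}L)=o(1)$, and $(m/K)\log m=o(m/\log m)$. So random subset sum is not $2^{m/\log m}$-hard.
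\end{proof}

\begin{thebibliography}{GKPX22}

\bibitem[AGH17]{AGH17}
P.~Austrin, V.~Guruswami, and J.~H{\aa}stad.
\newblock $(2+\varepsilon)$-Sat is NP-hard.
\newblock {\em SIAM J. Comput.}, 46(5), 2017.

\bibitem[AR05]{AR05}
D.~Aharonov and O.~Regev.
\newblock Lattice problems in NP $\cap$ coNP.
\newblock {\em J. ACM}, 52(5), 2005.

\bibitem[Ban93]{Ban93}
W.~Banaszczyk.
\newblock New bounds in some transference theorems in the geometry of numbers.
\newblock {\em Math. Ann.}, 296:625--635, 1993.

\bibitem[Ban10]{Ban10}
N.~Bansal.
\newblock Constructive algorithms for discrepancy minimization.
\newblock In {\em FOCS}, pages 3--10, 2010.

\bibitem[BN26]{BN26}
N.~Bansal and A.~Nikolov.
\newblock Discrepancy theory: an algorithmic and geometric perspective.
\newblock arXiv:2608.00140, 2026.

\bibitem[CNN11]{CNN11}
M.~Charikar, A.~Newman, and A.~Nikolov.
\newblock Tight hardness results for minimizing discrepancy.
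\newblock In {\em SODA}, 2011.

\bibitem[DNTT18]{DNTT18}
D.~Dadush, A.~Nikolov, K.~Talwar, and N.~Tomczak-Jaegermann.
\newblock Balancing vectors in any norm.
\newblock In {\em FOCS}, 2018.

\bibitem[GFL26a]{GFL26a}
S.~Guo, E.~X. Fang, and J.~Lu.
\newblock Vector balancing via directional total variation.
\newblock arXiv:2609.11189, 2026.

\bibitem[GFL26b]{GFL26b}
S.~Guo, E.~X. Fang, and J.~Lu.
\newblock Vector balancing in polynomial time.
\newblock arXiv:2609.23540, 2026.

\bibitem[GKPX22]{GKPX22}
D.~Gamarnik, E.~C. K{\i}z{\i}lda\u{g}, W.~Perkins, and C.~Xu.
\newblock Algorithms and barriers in the symmetric binary perceptron model.
\newblock In {\em FOCS}, 2022.

\bibitem[GL89]{GL89}
O.~Goldreich and L.~A. Levin.
\newblock A hard-core predicate for all one-way functions.
\newblock In {\em STOC}, 1989.

\bibitem[HRRY17]{HRRY17}
R.~Hoberg, H.~Ramadas, T.~Rothvoss, and X.~Yang.
\newblock Number balancing is as hard as Minkowski's theorem and shortest vector.
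\newblock In {\em IPCO}, 2017.

\bibitem[IN96]{IN96}
R.~Impagliazzo and M.~Naor.
\newblock Efficient cryptographic schemes provably as secure as subset sum.
\newblock {\em J. Cryptology}, 9(4), 1996.

\bibitem[KF15]{KF15}
P.~Kirchner and P.-A. Fouque.
\newblock An improved BKW algorithm for LWE with applications to cryptography and lattices.
\newblock In {\em CRYPTO}, 2015.

\bibitem[KL26]{KL26}
S.~R. Karingula and S.~Lovett.
\newblock An elementary proof of the Koml\'os conjecture.
\newblock arXiv:2609.20979, 2026.

\bibitem[Kun23]{Kun23}
D.~Kunisky.
\newblock The discrepancy of unsatisfiable matrices and a lower bound for the Koml\'os conjecture constant.
\newblock {\em SIAM J. Discrete Math.}, 37(2), 2023.

\bibitem[Lar19]{Lar19}
K.~G. Larsen.
\newblock Constructive discrepancy minimization with hereditary L2 guarantees.
\newblock In {\em STACS}, 2019.

\bibitem[LM12]{LM12}
S.~Lovett and R.~Meka.
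\newblock Constructive discrepancy minimization by walking on the edges.
\newblock In {\em FOCS}, 2012.

\bibitem[LPS10]{LPS10}
V.~Lyubashevsky, A.~Palacio, and G.~Segev.
\newblock Public-key cryptographic primitives provably as secure as subset sum.
\newblock In {\em TCC}, 2010.

\bibitem[LSV86]{LSV86}
L.~Lov\'asz, J.~Spencer, and K.~Vesztergombi.
\newblock Discrepancy of set-systems and matrices.
\newblock {\em European J. Combin.}, 7(2):151--160, 1986.

\bibitem[Mat13]{Mat13}
J.~Matou\v{s}ek.
\newblock The determinant bound for discrepancy is almost tight.
\newblock {\em Proc. Amer. Math. Soc.}, 141(2), 2013.

\bibitem[MNT20]{MNT20}
J.~Matou\v{s}ek, A.~Nikolov, and K.~Talwar.
\newblock Factorization norms and hereditary discrepancy.
\newblock {\em Int. Math. Res. Not.}, 2020(3), 2020.

\bibitem[NNN12]{NNN12}
A.~Newman, O.~Neiman, and A.~Nikolov.
\newblock Beck's three permutations conjecture: a counterexample and some consequences.
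\newblock In {\em FOCS}, 2012.

\bibitem[Spe85]{Spe85}
J.~Spencer.
\newblock Six standard deviations suffice.
\newblock {\em Trans. Amer. Math. Soc.}, 289(2):679--706, 1985.

\bibitem[VV25]{VV25}
N.~Vafa and V.~Vaikuntanathan.
\newblock Symmetric perceptrons, number partitioning and lattices.
\newblock In {\em STOC}, 2025.

\end{thebibliography}

\end{document}
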